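\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,booktabs,array}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Aop}{\mathcal A}
\newcommand{\Hs}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\title[Isolated initial singularities]{Classification of Isolated Initial Singularities for the Semilinear Heat Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

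\begin{document}

\begin{abstract}
For every $N\ge1$ and $p>1$ we determine all nonnegative solutions of $u_t-\Delta u=u^p$ in $\R^N$ that start from zero and are unbounded only at one initial point. Up to scaling there is exactly one if $p\le p_F=1+2/N$, there are exactly three if $p_F<p<p_S=(N+2)/(N-2)_+$, and there is none if $p\ge p_S$. Neither symmetry nor a bound near the singular point is assumed.

For $p<p_S$ the classification is local and holds over any bounded datum. A nonremovable isolated singularity is asymptotic to a multiple of the heat kernel if $p<p_F$, to Torebek's logarithmically corrected Gaussian if $p=p_F$, and to the Haraux--Weissler solution if $p>p_F$. On a bounded domain, the nonnegative solutions with a given datum and a given singular point form a totally ordered half-line. At $p=p_F$ the local classification extends to solutions of any sign in the class of Brezis and Cazenave. For $p>p_S$ isolated initial singularities are removable, under a subexponential bound along one sequence of times. An example shows that local removability can fail at $p=p_S$.
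\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge1$ and $p>1$, and put
\[
 \beta:=\frac1{p-1},\qquad p_F:=1+\frac2N,\qquad
 p_S:=\frac{N+2}{N-2}\quad(p_S:=\infty\text{ if }N\le2).
\]
A bounded initial datum determines, for a short time, exactly one bounded solution of
\begin{equation}\label{eq:main}
 u_t-\Delta u=\F(u):=|u|^{p-1}u .
\end{equation}
There may be other classical solutions, because a solution can become unbounded at one point as $t\downarrow0$ without changing its initial value. For $p_F<p<p_S$, Haraux and Weissler \cite{HW} found a positive solution
\begin{equation}\label{eq:profile}
 U^0(t,x)=t^{-\beta}f(x/\sqrt t),\qquad
 \Delta f+\tfrac12y\cdot\nabla f+\beta f+f^p=0,
\end{equation}
that tends to zero in $L^q$ for $1\le q<N(p-1)/2$. Torebek \cite{Torebek} recently reached the endpoint $p=p_F$, where the profile is a Gaussian whose mass vanishes logarithmically. By localizing it he answered two questions of Brezis and Cazenave \cite{BC} on uniqueness and positivity in $C([0,T];L^1)$. He also showed that his solution is unique, up to sign and scaling, among solutions of one sign whose similarity profile tends to zero in a Gaussian weighted norm. He left open what happens outside that class.

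We study the converse of these constructions: what are \emph{all} the ways in which a solution can be singular at one initial point? For $-\Delta u=u^p$ with $p\le p_S$, isolated singularities were classified by Lions \cite{Lions}, Aviles \cite{Aviles}, Gidas and Spruck \cite{GS}, and Caffarelli, Gidas and Spruck \cite{CGS}. For the heat equation with absorption the corresponding theory is due to Brezis and Friedman \cite{BF}, Brezis, Peletier and Terman \cite{BPT}, and Oswald \cite{Oswald}. For \eqref{eq:main} there are upper bounds when $p<p_S$ \cite{Taliaferro,PQS,Quittner}, but we know of no classification for any $p\ge p_F$.

\paragraph{Notion of solution.}
Throughout, $\Omega$ is $\R^N$ or a bounded smooth domain containing the origin, and all balls are centered at the origin unless indicated otherwise.

\begin{definition}
Let $u_0\in L^\infty(\Omega)$ and $0<T<\infty$. A classical solution $u$ of \eqref{eq:main} in $(0,T]\times\Omega$ is a \emph{punctured solution} with datum $u_0$ if it is bounded on $\{t+|x|\ge\delta\}$ for every $\delta>0$ and $u(t)\to u_0$ in $L^1_{\rm loc}(\Omega\setminus\{0\})$ as $t\downarrow0$. Its singularity is \emph{removable} if $u$ is bounded.

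We write $\PP_T(\Omega,u_0)$ for the set of punctured solutions that are also continuous on $(0,T]\times\overline\Omega$ and vanish on $\partial\Omega$, and $\PP_T^+(\Omega,u_0)$ for its nonnegative elements.
\end{definition}

The definition imposes no condition at the point $(0,0)$.

\subsection{Main results}

Equation \eqref{eq:main} is invariant under $u\mapsto u_\lambda(t,x):=\lambda^{2\beta}u(\lambda^2t,\lambda x)$. In the first theorem, solutions are continued to their maximal existence time.

\begin{theorem}[Solutions issuing from a point]\label{thm:global}
Let $N\ge1$ and $p>1$. The nonzero elements of $\bigcup_{T>0}\PP^+_T(\R^N,0)$ are radial and nonincreasing in $|x|$, and they are exactly the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $p\le p_F$: the rescalings $U_\lambda$, $\lambda>0$, of one solution $U$.
\item If $p_F<p<p_S$: the self-similar solution $U^0$ and the rescalings of two solutions $U^-<U^0<U^+$. The solution $U^+$ blows up in finite time, while $U^-$ is global and $t^\beta\|U^-(t)\|_\infty\to0$ as $t\to\infty$.
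\item If $p\ge p_S$: there are none.
\end{enumerate}
\end{theorem}

The next two theorems are local, so no boundary condition is imposed. Let
\[
 \rho(y):=(4\pi)^{-N/2}e^{-|y|^2/4},\qquad G(t,x):=t^{-N/2}\rho(x/\sqrt t),\qquad
 C_N:=(2\pi N)^{N/2}\Bigl(1+\frac2N\Bigr)^{N^2/4}.
\]

\begin{theorem}[Local classification below the Sobolev exponent]\label{thm:local}
Let $1<p<p_S$, and let $u\ge0$ be a punctured solution in a ball $B$, with any bounded datum $u_0$. If the singularity is not removable, then, uniformly in $x\in B$ as $t\downarrow0$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u=kG+o(t^{-N/2})$ for some $k>0$, if $p<p_F$;
\item $u=C_N(\log(1/t))^{-N/2}\bigl(G+o(t^{-N/2})\bigr)$, if $p=p_F$;
\item $u=U^0+o(t^{-\beta})$, if $p_F<p<p_S$.
\end{enumerate}
If $p=p_F$, the assumption $u\ge0$ may be replaced by $u(t)\to u_0$ in $L^1(B)$. Then \textup{(ii)} holds for $u$ or for $-u$.
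\end{theorem}

\begin{theorem}[Removability above the Sobolev exponent]\label{thm:remove}
Let $p>p_S$, and let $u\ge0$ be a punctured solution in a ball $B$, with any bounded datum. Assume that
\begin{equation}\label{eq:growth}
 \liminf_{t\downarrow0}\,t^{2\beta}\log\bigl(1+\|u(t)\|_{L^\infty(B)}\bigr)=0,
\end{equation}
or else that $u$ is radial and nonincreasing in $|x|$. Then the singularity is removable.
\end{theorem}

Condition \eqref{eq:growth} holds, for example, if $\|u(t_n)\|_\infty\le t_n^{-M}$ for some $M$ and one sequence $t_n\downarrow0$.

\begin{theorem}[All solutions with a given datum and singular point]\label{thm:line}
Let $1<p<p_S$, let $\Omega$ be bounded, and let $u_0\in L^\infty(\Omega)$. Suppose that the bounded solution $V$ of the Dirichlet problem with datum $u_0$ exists on $[0,T]$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u_0\ge0$, any two distinct elements of $\PP^+_T(\Omega,u_0)$ are strictly ordered in $(0,T]\times\Omega$, and $u\mapsto\|u(T)\|_\infty$ is a bijection from $\PP_T^+(\Omega,u_0)$ onto $[\|V(T)\|_\infty,\infty)$.
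\item If $p=p_F$, any two distinct elements of $\PP_T(\Omega,u_0)$ that converge to $u_0$ in $L^1(\Omega)$ are strictly ordered, whatever their signs.
\end{enumerate}
\end{theorem}

At $p=p_S$ the zero datum is rigid by Theorem~\ref{thm:global}. A positive datum need not be, so Theorem~\ref{thm:remove} does not extend to $p=p_S$.

\begin{proposition}[The Sobolev exponent]\label{prop:critical}
Let $N=3$ and $p=5$. Let $u_0\in C^1(\overline{B_1})$ be radial, nonincreasing, positive in $B_1$ and zero on $\partial B_1$. For some $T>0$, the set $\PP_T^+(B_1,u_0)$ contains an unbounded, radially nonincreasing solution.
\end{proposition}

\begin{remark}[The doubly critical case]
At $p=p_F$, Theorem~\ref{thm:global} shows that the solution of \cite{Torebek} is the only positive one up to scaling, without any Gaussian hypothesis. Theorem~\ref{thm:local} is a converse to the construction with finitely many signed cores in \cite{Torebek}. Every solution in the Brezis--Cazenave class with a bounded datum has one of the two core profiles at each isolated interior singular point.
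\end{remark}

\subsection{Ideas of the proofs}

For $p<p_S$, Quittner's universal bound and a barrier place the singular part of $u$ in a Gaussian space. In similarity variables it then converges to a steady state as $\log t\to-\infty$. For $p\ge p_F$ the relevant linearization has one nonnegative eigenvalue, and the rest of its spectrum lies in $(-\infty,-1/2]$. This forces the difference of two singular solutions to have a sign. The ordering yields the uniqueness statements, and shooting in one parameter yields existence.

For $p\ge p_S$ there is no universal bound, and we use two other tools. The first is the functional
\[
 \int\frac{|x|^2}2\Bigl(\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1}\Bigr)dx-\frac N{2(p+1)}\int u^2\,dx .
\]
By Pohozaev's identity it decreases in time when $p\ge p_S$. It also has the structure needed in Levine's concavity argument \cite{Levine}, which we run toward $t=0$ to obtain uniqueness.

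The second tool replaces moving planes when the background is not symmetric. We reflect in a plane that travels in time and multiply by a Galilean factor, as in the reflection principle for Brownian motion with drift. Convexity of $u^p$ then absorbs the background. This controls $u$ outside a ball of radius $Ct^{1/2+\beta}$, far below the parabolic scale, with no a priori estimate.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} contains estimates used for all exponents. Section~\ref{sec:sub} treats $p<p_S$, and Section~\ref{sec:super} treats $p\ge p_S$. Section~\ref{sec:remarks} compares the results with earlier work and lists what remains open. Two smallness lemmas are proved in the appendix.

\section{The singular part and its Gaussian decay}\label{sec:prelim}

\subsection{Subtracting the bounded solution}\label{sec:setting}

If $u\in\PP_T(\Omega,u_0)$, let $V$ be the bounded solution with the same datum and boundary condition. If $u$ is a punctured solution in a ball, rescale so that the ball is $B_2$ and put $\Omega=B_1$. In that case let $V$ be the bounded solution in $\Omega$ with datum $u_0$ that equals $u$ on $\partial\Omega$. After decreasing $T$ if necessary, $|V|\le K$ on $(0,T]\times\Omega$, and $V\ge0$ if $u\ge0$. The \emph{singular part} $w:=u-V$ solves
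\begin{equation}\label{eq:linear}
 w_t-\Delta w=Qw\ \text{ in }(0,T]\times\Omega,\qquad w=0\ \text{ on }\partial\Omega,
\end{equation}
where $0\le Q=\int_0^1\F'(V+sw)\,ds\le p(|w|+K)^{p-1}$.

We have $w(t)\to0$ uniformly on $\{|x|\ge\delta\}$ for every $\delta>0$. Indeed, let $\psi$ be smooth, zero near the origin and equal to one outside a small ball. By interior gradient estimates, $|(\partial_t-\Delta)(\psi w)|\le Ct^{-1/2}$. Since $\psi w$ is bounded and has zero initial and boundary values, $|\psi w|\le C\sqrt t$.

Let $S(t)$ be the Dirichlet heat semigroup of $\Omega$. For $0<s<t$, comparison gives
\begin{equation}\label{eq:compare}
 w_\pm(t)\le\exp\Bigl(\int_s^t\|Q\|_\infty\Bigr)S(t-s)w_\pm(s),\qquad
 w(t)\ge S(t-s)w(s)\ \text{ if }w\ge0 .
\end{equation}
Letting $s\downarrow0$, we see that the singularity is removable if and only if $w\equiv0$. If $u\ge0$, then $w_-\le K$ and $Q\le pK^{p-1}$ on $\{w<0\}$, so the same argument gives $w\ge0$.

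\begin{lemma}[Gaussian bound]\label{lem:gauss}
Let $\delta\ge0$ and $A\ge1$, and let $w$ solve \eqref{eq:linear}. Suppose that, for every $\delta'>\delta$, $w$ and $Q$ are bounded on $\{|x|\ge\delta'\}$ and $w(t)\to0$ uniformly there. If $t^\beta|w|+t|Q|\le A$ for $|x|\ge\delta+\sqrt t$, then
\[
 |w(t,x)|\le C(A,p)\,t^{-\beta}e^{-(|x|-\delta)^2/(5t)}\qquad\text{for }|x|\ge\delta+\sqrt t .
\]
\end{lemma}

\begin{proof}
Let $\delta'>\delta$, $R=5\sqrt{A+\beta}$, $\xi=(x_1-\delta')/\sqrt t$ and $\Psi=At^{-\beta}e^{(R^2-\xi^2)/5}$. For $\xi\ge R$,
\[
 \Psi_t-\Delta\Psi=\Bigl(\frac{\xi^2}{25}+\frac25-\beta\Bigr)\frac\Psi t\ge|Q|\Psi .
\]
Moreover $|w|\le\Psi$ where $\xi=R$ and on $\partial\Omega$. In $\{\xi\ge R\}$ the functions $w$ and $Q$ are bounded, and $w(t)\to0$ uniformly. The maximum principle gives $|w|\le\Psi$ there. Let $\delta'\downarrow\delta$ and vary the direction of the $x_1$ axis. In the remaining range $|x|\le\delta+R\sqrt t$ the claim follows from the hypothesis.
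\end{proof}

\begin{lemma}[Small singularities]\label{lem:small}
If $p>p_F$ and the singular part satisfies $t^\beta\|w(t)\|_\infty\to0$, then $w\equiv0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:gauss} gives $\|w(s)\|_1\le Cs^{N/2-\beta}$. Fix $0<\eps<N/2-\beta$. Since $t\|Q(t)\|_\infty\to0$, \eqref{eq:compare} gives, for small $t$, $\|w(t)\|_1\le(t/s)^\eps\|w(s)\|_1\to0$ as $s\downarrow0$. Uniqueness of bounded solutions covers later times.
\end{proof}

\subsection{Two consequences of positivity}

If $u\ge0$ is a classical solution in $[t,t+r^2]\times\overline{B_r}$, then
\begin{equation}\label{eq:kaplan}
 \inf_{B_r}u(t)\le C(N,p)\,r^{-2\beta}.
\end{equation}
This is Kaplan's estimate \cite{Kaplan}. The average $m$ of $u$ against the first Dirichlet eigenfunction of $B_r$ satisfies $m'\ge m^p-Cr^{-2}m$ and stays finite for a time $r^2$.

\begin{lemma}[Symmetry]\label{lem:radial}
Every $u\in\PP_T^+(\R^N,0)$ is radial and nonincreasing in $|x|$.
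\end{lemma}

\begin{proof}
This is Alexandrov's reflection argument. Let $\lambda>0$, let $x^*$ be the reflection of $x$ in $\{x_1=\lambda\}$, and put $d=u(t,x)-u(t,x^*)$ in $\{x_1>\lambda\}$. There $d_+\le u$, and $u$ is bounded and tends to zero uniformly as $t\downarrow0$. Also $d_t-\Delta d\le pu^{p-1}d$ where $d>0$, and $d=0$ on the plane. Hence $d\le0$. As $\lambda>0$ and the direction are arbitrary, $u(t,x)\le u(t,x')$ whenever $|x'|<|x|$.
\end{proof}

\section{Exponents below the Sobolev exponent}\label{sec:sub}

In this section $1<p<p_S$. We use two known results.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item (\cite[Theorems 4 and 5]{Quittner}, building on \cite{PQS}.) A nonnegative classical solution in $(0,T)\times D$, where $D$ is any domain, satisfies
\[
 u\le C(N,p)\bigl(t^{-\beta}+(T-t)^{-\beta}+\operatorname{dist}(x,\partial D)^{-2\beta}\bigr).
\]
The second term is absent if $T=\infty$, and the third if $D=\R^N$. If $D$ is bounded and smooth and $u=0$ on $\partial D$, the third term may be replaced by $1$, with $C=C(p,D)$.
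\item (\cite{HW,Yanagida,DH}.) For $p_F<p<p_S$, the profile equation in \eqref{eq:profile} has exactly one positive radial solution $f$ with $|y|^{2\beta}f(y)\to0$ as $|y|\to\infty$.
\end{enumerate}

\subsection{Similarity variables and convergence}

For a function $\eta$ on $(0,T]\times\Omega$, extended by zero outside $\Omega$, put
\[
 \hat\eta(\tau,y):=t^\beta\eta(t,\sqrt t\,y),\qquad\tau=\log t .
\]
Let $\Hs=L^2(e^{|y|^2/4}dy)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$; note that $\Hs\subset L^1$. The operator $\Lop=\Delta+\frac12y\cdot\nabla+\beta$ is conjugate to a harmonic oscillator. It is essentially self-adjoint on $C_c^\infty\subset\Hs$, has compact resolvent, and has eigenvalues $\beta-(N+k)/2$, $k\ge0$, with ground state $\rho$; see \cite{EK}. Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ near the origin, and put $\chi_\tau(y)=\chi(e^{\tau/2}y)$.

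Write $v:=\hat w$. Since $\F'$ is locally H\"older continuous with exponent $\min\{1,p-1\}$, whenever $v$ is bounded we have
\begin{equation}\label{eq:v}
 v_\tau=\Lop v+\F(v)+O(e^{\gamma\tau})\,v\quad\text{in }e^{-\tau/2}\Omega,\qquad\gamma:=\min\{1,\beta\}.
\end{equation}

Call a \emph{profile} any nonnegative solution of $\Lop g+g^p=0$ with $g\le Ce^{-|y|^2/5}$. A profile generates a self-similar element of $\PP_1^+(\R^N,0)$, so it is radial by Lemma~\ref{lem:radial}. By (B) and the strong maximum principle, it equals $0$ or $f$ if $p>p_F$. If $p\le p_F$, integration gives $(\beta-N/2)\int g+\int g^p=0$, so $g=0$.

\begin{lemma}[Convergence]\label{lem:conv}
If $u\ge0$, then $0\le v\le Ce^{-|y|^2/5}$, and $v(\tau)$ converges uniformly to a profile as $\tau\to-\infty$.
\end{lemma}

\begin{proof}
By (A), $t^\beta w+tQ\le C$, so Lemma~\ref{lem:gauss} gives the first assertion. For very negative $\tau$, interior estimates give $|\nabla v|\le Ce^{-|y|^2/6}$ on the support of $\chi_\tau$. By \eqref{eq:v}, $z=\chi_\tau v$ solves $z_\tau=\Lop z+z^p+h$ with $\|h\|\le Ce^{\gamma\tau}$, because the cutoff errors are $O(e^{-|y|^2/6})$ and are supported in $|y|\ge ce^{-\tau/2}$. The energy
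\[
 E(\tau)=\int\Bigl(\frac{|\nabla z|^2}2-\frac\beta2z^2-\frac{z^{p+1}}{p+1}\Bigr)e^{|y|^2/4}dy
\]
is bounded and satisfies $E'\le-\frac12\|z_\tau\|^2+\frac12\|h\|^2$. Hence $\|z_\tau\|^2$ is integrable at $-\infty$. The orbit of $z$ is precompact in the supremum norm. By parabolic compactness, each of its limit points at $-\infty$ is therefore a profile. The set of limit points is connected and has at most two elements, so it is a single point.
\end{proof}

\subsection{The dominant mode}

In this subsection $p_F\le p<p_S$, and we set $f:=0$ if $p=p_F$. Let $\Aop:=\Lop+pf^{p-1}$.

\begin{lemma}[Spectrum]\label{lem:spectrum}
The largest eigenvalue $\mu$ of $\Aop$ is nonnegative and simple, with a normalized eigenfunction $\varphi>0$. All other eigenvalues are at most $-1/2$.
\end{lemma}

\begin{proof}
This is clear if $p=p_F$, so let $p>p_F$. The largest eigenvalue is simple and has a positive eigenfunction. Apply Lemmas~\ref{lem:gauss} and~\ref{lem:radial} and interior estimates to $U^0$. They give $f'\le0$ and $f+|f'|\le Ce^{-r^2/6}$. Since $\langle\Aop f,f\rangle=(p-1)\langle f^p,f\rangle$, we have $\mu>0$.

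Differentiating $U^0$ in $x_j$ and in $t$ shows that $\partial_jf$ and $\Lambda f:=\beta f+\frac12rf'$ are eigenfunctions, with eigenvalues $-1/2$ and $-1$. Decompose $\Hs$ by spherical harmonics, or into even and odd functions if $N=1$. Since $f'$ has one sign, $-1/2$ is the largest eigenvalue in degree one. Higher degrees have smaller eigenvalues. By Sturm's theorem it remains to show that $\Lambda f$ has exactly one zero in $(0,\infty)$, for then $-1$ is the second radial eigenvalue.

The zeros of $\Lambda f$ are the critical points of $g(s)=e^{2\beta s}f(e^s)$. This function solves
\[
 g''+\bigl(b+\tfrac12e^{2s}\bigr)g'-\ell g+g^p=0,\qquad b=N-2-4\beta<0,\quad\ell=2\beta(N-2-2\beta).
\]
The quantity $H=\frac12g'^2-\frac\ell2g^2+\frac1{p+1}g^{p+1}$ vanishes at $\pm\infty$ and satisfies $H'=-(b+\frac12e^{2s})g'^2$. So it first increases and then decreases, and $H\ge0$. At a critical point, therefore, $g^{p-1}\ge\frac{p+1}2\ell$. Since $g>0$, this gives $g^{p-1}>\ell$, that is, $g''<0$. Every critical point is a strict maximum, so there is exactly one.
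\end{proof}

The first part of the next proof is a dominant mode argument in the spirit of Merle and Zaag \cite{MZ}.

\begin{proposition}[Sign of singular linear solutions]\label{prop:sign}
Let $d\not\equiv0$ solve \eqref{eq:linear} with a potential $Q$ that is bounded on $\{t+|x|\ge\delta\}$ for each $\delta>0$. Assume that
\[
 |\hat d|\le Ce^{-|y|^2/5},\qquad\sup_{x\in\Omega}\bigl|tQ(t,x)-pf(x/\sqrt t)^{p-1}\bigr|\to0\quad(t\downarrow0).
\]
Then, after a change of sign, $d>0$ in $(0,T]\times\Omega$ and $\hat d/\|\hat d\|\to\varphi$ in $\Hs$ as $\tau\to-\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1: differential inequalities.}
Let $\eta$ solve the same linear problem on some time interval, with $|\hat\eta|\le C_\eta e^{-|y|^2/5}$. Put $n=\|\hat\eta\|^2$ and $\alpha=\alpha[\eta]=\langle\hat\eta,\chi_\tau\varphi\rangle$. We claim that
\begin{equation}\label{eq:modes}
 |\alpha'-\mu\alpha|\le\eps\sqrt n,\qquad n'\le2\mu\alpha^2-(n-\alpha^2)+\eps n,
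\end{equation}
where $\eps=\eps(\tau)\to0$ as $\tau\to-\infty$, independently of $\eta$.

The function $(\partial_\tau+\Aop-\mu)(\chi_\tau\varphi)$ is bounded by $C(\varphi+|\nabla\varphi|)$ and supported in $|y|\ge ce^{-\tau/2}$. It therefore tends to zero in $\Hs$, which gives the first inequality. For the second, multiply the equation by $\hat\eta$. There is no boundary term because $\eta=0$ on $\partial\Omega$. Then use Lemma~\ref{lem:spectrum} and $\|\chi_\tau\varphi-\varphi\|\to0$.

While $n>0$, the ratio $r=\alpha^2/n\in[0,1]$ thus satisfies
\begin{equation}\label{eq:ratio}
 r'\ge r(1-r)-3\eps .
\end{equation}
Fix $\tau_0$ such that $3\eps<1/4$ for $\tau\le\tau_0$. Up to time $\tau_0$, the condition $r\ge1/2$ is preserved forward in time.

\medskip
\textbf{Step 2: the first mode dominates.}
Take $\eta=d$. By forward uniqueness, $n>0$ near $-\infty$. For each $\delta>0$, \eqref{eq:ratio} bounds $r'$ below by a positive constant when $r\in[\delta,1-\delta]$ and $\tau$ is very negative. Hence $r\to0$ or $r\to1$ as $\tau\to-\infty$. In the first case \eqref{eq:modes} gives $n'\le-n/2$ near $-\infty$, which is impossible for a bounded positive $n$. So $r\to1$. After a change of sign, $\hat d/\|\hat d\|\to\varphi$. In particular $\|\hat d_-\|=o(\|\hat d\|)$.

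\medskip
\textbf{Step 3: the negative part vanishes.}
Fix $\tau\le\tau_0$ and $k>0$. For $0<s<e^\tau$ let $\eta^s$ solve the linear problem with $\eta^s(s)=d_-(s)$. By comparison, $d_-\le\eta^s\le C_se^{-|x|^2/(4t+s)}$ for $t\ge s$. So Step~1 applies to $d-k\eta^s$.

If $s$ is small, this function has $r>1/2$ and $\alpha>0$ at time $s$, by Step~2. Its coefficient $\alpha$ cannot vanish before $\tau_0$ unless the function vanishes identically, and then it remains zero. Consequently
\[
 k\langle\hat d_-(\tau),\chi_\tau\varphi\rangle\le k\,\alpha[\eta^s](\tau)\le\alpha[d](\tau).
\]
As $k$ is arbitrary, $d\ge0$ near $x=0$ for $t\le e^{\tau_0}$. On the rest of the cylinder $Q$ is bounded, so the maximum principle gives $d\ge0$ everywhere. The strong maximum principle gives $d>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\textbf{Step 1: $p>p_F$.}
By Lemma~\ref{lem:conv}, $v\to f$ or $v\to0$ uniformly. In the second case the singularity is removable by Lemma~\ref{lem:small}.

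\medskip
\textbf{Step 2: $p<p_F$.}
By \eqref{eq:compare}, $w(T,0)\ge c\int\chi w(s)$ for $s\le T/2$. Together with the Gaussian bound this gives $\|w(s)\|_1\le C$. Since $tQ\le C$, \eqref{eq:compare} with $s=t/2$ gives $w\le Ct^{-N/2}$. Thus $\|Q(t)\|_\infty\le Ct^{-N(p-1)/2}$ is integrable. Along a sequence $s\downarrow0$ we have $w(s)\rightharpoonup k\delta_0$ with $k\ge0$, and \eqref{eq:compare} yields
\begin{equation}\label{eq:dirac}
 kS(t)\delta_0\le w(t)\le(1+o(1))\,kS(t)\delta_0 .
\end{equation}
If $k=0$, the singularity is removable. Since $S(t)\delta_0=G+O(e^{-c/t})$, we obtain (i).

\medskip
\textbf{Step 3: $p=p_F$, smallness and sign.}
Here $\beta=N/2$. If $u\ge0$, then $\|v(\tau)\|_\infty\to0$ by Lemma~\ref{lem:conv}. Suppose instead that $u(t)\to u_0$ in $L^1$, so that $\|w(t)\|_1\to0$. By \eqref{eq:compare}, $m(t)=\|w(t)\|_\infty$ satisfies
\[
 m(t)\le C\|w(s)\|_1(t-s)^{-\beta}\exp\Bigl(C\int_s^tm^{p-1}\Bigr).
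\]
Lemma~\ref{lem:boot}, with initial time tending to zero, gives $t^\beta m(t)\le C\sup_{s\le t}\|w(s)\|_1$ for small $t$. So again $\|v(\tau)\|_\infty\to0$.

In both cases Lemma~\ref{lem:gauss} applies, and so does Proposition~\ref{prop:sign} with $d=w$. After replacing $u$ by $-u$ if necessary, $w>0$ and $v/\|v\|\to\rho/\|\rho\|$ in $\Hs$.

\medskip
\textbf{Step 4: the logarithmic law.}
Let $a(\tau)=\int\chi w\,dx=\int\chi_\tau v\,dy$. Then $a\to0$ and $v/a\to\rho$ in $L^1$. By \eqref{eq:v},
\begin{equation}\label{eq:mass}
 a'=\int\chi_\tau v^p\,dy+O(e^{\gamma\tau})\,a .
\end{equation}
In particular $a'=o(a)$, so $a(\tau-\log2)\sim a(\tau)$. Since $t\|Q\|_\infty\to0$, \eqref{eq:compare} gives $w(t)=(1+o(1))S(t/2)w(t/2)$ pointwise. The $L^1$--$L^\infty$ estimate for $S$ now shows that $v/a\to\rho$ uniformly.

The integral in \eqref{eq:mass} is therefore $(\kappa+o(1))a^p$, where $\kappa=\int\rho^p=(4\pi)^{-1}p^{-N/2}$. The last term of \eqref{eq:mass} is removed by an integrating factor that tends to $1$ at $-\infty$. Integration gives $a^{1-p}\sim(p-1)\kappa|\tau|$, that is, $a\sim C_N|\tau|^{-N/2}$. This is the amplitude law of \cite{Torebek}, and (ii) follows. \qed

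\subsection{Proof of Theorem~\ref{thm:line}}

We also prove (i) for $\Omega=\R^N$ and $u_0=0$. In that case the Gaussian bound ensures that suprema are attained.

\medskip
\textbf{Step 1: ordering.}
Let $d=u_1-u_2$ be the difference of two solutions. It solves \eqref{eq:linear} with $Q=\int_0^1\F'(u_2+sd)\,ds$. By the strong maximum principle and forward uniqueness, it suffices to show that $d\ge0$ or $d\le0$.

If $p=p_F$, then $t\|Q\|_\infty\to0$ in both (i) and (ii), by Step~3 above, and Proposition~\ref{prop:sign} applies. If $p>p_F$ and one solution is $V$, the other lies above it by Section~\ref{sec:setting}. If neither is $V$, both satisfy Theorem~\ref{thm:local}(iii), and Proposition~\ref{prop:sign} applies again. If $p<p_F$, label the solutions so that $k_1\ge k_2$ in \eqref{eq:dirac}. Then $\|d_-(s)\|_1\to0$ and $\|Q\|_\infty$ is integrable, so $d_-=0$ by \eqref{eq:compare}.

This proves the ordering, and with it the injectivity of $u\mapsto\|u(T)\|_\infty$ in (i).

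\medskip
\textbf{Step 2: shooting.}
Let $M>\|V(T)\|_\infty$. For small $\delta>0$ choose $0\le\phi\in C_c^\infty(B_\delta)$ with $\phi\not\equiv0$. Let $u^A$ be the bounded solution with datum $u_0+A\phi$. Let $I$ be the set of $A\ge0$ such that $u^A$ exists beyond $T$ and $\|u^A(T)\|_\infty<M$. It is a relatively open interval containing $0$. It is bounded because $u^A(T)\ge AS(T)\phi$.

For $A\in I$, the solution exists up to a time $T+T_M$, where $T_M>0$ depends only on $M$ and $p$. Hence (A) gives $u^A\le Ct^{-\beta}$ on $(0,T]$, with $C$ independent of $A$ and $\delta$. By continuous dependence, the solution with $A=\sup I$ obeys the same bound, exists beyond $T$, and has $\|u^A(T)\|_\infty=M$. Lemma~\ref{lem:gauss} gives
\[
 0\le u^A-V\le Ct^{-\beta}e^{-(|x|-\delta)_+^2/(5t)}.
\]
As $\delta\downarrow0$, a subsequence converges uniformly on $[s,T]\times\overline\Omega$ for every $s>0$. By the last bound, the limit belongs to $\PP_T^+(\Omega,u_0)$. Its supremum at time $T$ is $M$. \qed

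\subsection{Proof of Theorem~\ref{thm:global}(i) and (ii)}

Symmetry is Lemma~\ref{lem:radial}. Now $v=\hat u$, and rescaling $u$ translates $v$ in $\tau$. By the ordering just proved, two solutions with $v_1(\tau_1,0)=v_2(\tau_2,0)$ are rescalings of each other.

If $p\le p_F$, nonzero solutions exist by shooting. For each of them $v(\cdot,0)$ is continuous, positive, and tends to $0$ at $-\infty$. Any two such functions take a common value, which proves (i).

If $p>p_F$, every nonzero solution has $v\to f$ at $-\infty$. By ordering, $v\equiv f$, $v<f$ or $v>f$. All three cases occur, since $M$ can be any positive number in the shooting argument. Two solutions on the same side of $f$ again take a common value at $y=0$, so they differ by a rescaling. This defines $U^\pm$.

For $h>0$, the functions $v$ and $v(\cdot+h)$ are ordered. Since $v(\tau-kh)\to f$ as $k\to\infty$, it follows that $v$ decreases in $\tau$ for $U^-$ and increases for $U^+$. The solution $U^-<U^0$ is global, and its $v$ decreases to a profile below $f$, which must be $0$. If $U^+$ were global, (A) and Lemma~\ref{lem:gauss} would give $v\le Ce^{-|y|^2/5}$ for all $\tau$. Then $v$ would increase to a profile above $f$, and there is none. \qed

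\section{Exponents at and above the Sobolev exponent}\label{sec:super}

In this section $N\ge3$ and $p\ge p_S$. Equivalently, $2\sigma:=N-2-4\beta\ge0$.

\subsection{A weighted concavity argument}

For a classical solution $u$ and $c\in\R$ put
\[
 e=\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1},\qquad j_c=\frac{|x|^2}2e-\frac c2u^2,\qquad
 X_c=\Bigl(\frac{|x|^2}2u_t-x\cdot\nabla u-cu\Bigr)\nabla u+xe .
\]
Multiplying the equation by $u_t$, by $x\cdot\nabla u$ and by $u$ gives
\begin{align*}
 e_t&=\operatorname{div}(u_t\nabla u)-u_t^2,\\
 u_t\,x\cdot\nabla u&=\operatorname{div}\bigl((x\cdot\nabla u)\nabla u-xe\bigr)+Ne-|\nabla u|^2,\\
 uu_t&=\operatorname{div}(u\nabla u)-|\nabla u|^2+|u|^{p+1}.
\end{align*}
These combine to
\begin{equation}\label{eq:identity}
 \partial_tj_c=\operatorname{div}X_c-\frac{|x|^2}2u_t^2-\Bigl(\frac{N-2}2-c\Bigr)|\nabla u|^2-\Bigl(c-\frac N{p+1}\Bigr)|u|^{p+1}.
\end{equation}
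We have $N/(p+1)\le(N-2)/2$, with strict inequality if $p>p_S$.

\begin{proposition}[Liouville theorem]\label{prop:liouville}
Let $U$ be a classical solution of \eqref{eq:main}, of any sign, in $(0,T]\times(\R^N\setminus\{0\})$, with
\[
 |U|\le C|x|^{-2\beta}e^{-|x|^2/(6t)} .
\]
If $p=p_S$, assume also that $U$ is classical at $x=0$ for $t>0$. Then $U\equiv0$.
\end{proposition}

\begin{proof}
Extended by zero to $t\le0$, the function $U$ remains a solution for $x\ne0$. Interior estimates in $(t-|x|^2,t]\times B_{|x|/2}(x)$ give
\[
 |U|+|x||\nabla U|+|x|^2|U_t|\le C|x|^{-2\beta}e^{-|x|^2/(24t)} .
\]
Take $c=N/(p+1)$ and define
\[
 J(t)=\int j_c\,dx,\qquad I(t)=\frac12\int|x|^2U^2dx,\qquad P(t)=\frac12\int_0^t\!\!\int|x|^2U_s^2\,dx\,ds .
\]
Since $4\beta<N$, dominated convergence gives $J(0+)=I(0+)=0$.

The flux of $X_c$ through $\{|x|=r\}$ tends to zero as $r\to\infty$. It also tends to zero as $r\to0$, locally uniformly in $t>0$: it is $O(r^{2\sigma})$ if $p>p_S$, and $U$ is regular at $x=0$ if $p=p_S$. Thus \eqref{eq:identity} gives $P\le-J$. Integration by parts, with inner boundary terms of size $O(r^{N-4\beta})$, gives
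\[
 I'=\int\bigl(-|x|^2|\nabla U|^2+NU^2+|x|^2|U|^{p+1}\bigr)
 =-2(p+1)J+\frac{p-1}2\int|x|^2|\nabla U|^2\ge2(p+1)P .
\]
The Cauchy--Schwarz inequality, in space and in time respectively, gives $I'^2\le4IP'$ and $I\le tP$.

Suppose that $I(t_1)>0$, and let $t_0\in[0,t_1)$ be the last zero of the nondecreasing function $I$. On $(t_0,t_1]$ we have $4IP'\ge I'^2\ge2(p+1)PI'$, so $PI^{-(p+1)/2}$ is nondecreasing. Hence
\[
 0<I\le t_1P\le CI^{(p+1)/2}\qquad\text{on }(t_0,t_1].
\]
This contradicts $I(t)\to0$ as $t\downarrow t_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}(iii)]
Let $u\in\PP_T^+(\R^N,0)$ and $t\le T/2$. By Lemma~\ref{lem:radial} and \eqref{eq:kaplan}, $u\le C|x|^{-2\beta}$ for $|x|\le\sqrt t$, and $u\le Ct^{-\beta}$ for $|x|\ge\sqrt t$. By Lemma~\ref{lem:gauss}, Proposition~\ref{prop:liouville} applies on $(0,T/2]$. Hence $u\equiv0$.
\end{proof}

\subsection{Reflection in a travelling plane}

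\begin{lemma}[Approximate radial monotonicity]\label{lem:reflect}
Let $u\ge0$ be a punctured solution in $(0,T]\times B_2$. There are $K_1,T_1>0$ such that
\[
 u(t,x)\le u(t,x')+K_1\qquad\text{whenever }t\le T_1\text{ and }|x'|+K_1t^{1/2+\beta}\le|x|\le1 .
\]
\end{lemma}

\begin{proof}
We may assume $T\le1/16$. Let $K\ge1$ bound $u_0$, and also $u+\sqrt t|\nabla u|$ on $\{1/2\le|x|\le1\}$. Put $A=3e^{5/4}K$. Fix $t_1\le T$ so small that $\eps:=8A(2t_1)^\beta\le1$. For $\lambda_0>0$ let
\[
 \lambda(t)=\lambda_0+\eps\sqrt t,\qquad\xi=\frac{x_1-\lambda(t)}{\sqrt t},\qquad
 \theta=e^{-\lambda'(t)(x_1-\lambda(t))}=e^{-\eps\xi/2}.
\]
We work in $\Sigma=\{0<t\le t_1,\ |x|<1,\ \xi>0\}$. Let $u^*(t,x)=u(t,x^*)$, where $x^*\in B_1$ is the reflection of $x$ in $\{x_1=\lambda(t)\}$.

\medskip
\textbf{Step 1: a supersolution.}
We have $(\partial_t-\Delta)u^*=(u^*)^p-2\lambda'\partial_1u^*$ and $\partial_1\theta=-\lambda'\theta$. The first order terms cancel in the product, and $\lambda''<0$ gives
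\[
 (\partial_t-\Delta)(\theta u^*)=\theta(u^*)^p-\lambda''(x_1-\lambda)\theta u^*\ge\theta(u^*)^p .
\]
Let $h(\xi)=A\int_0^\xi e^{-s^2/4-s}ds$. Then
\[
 3K\min\{1,\xi\}\le h\le A\min\{1,\xi\},\qquad(\partial_t-\Delta)h(\xi)=\frac{h'(\xi)}t\Bigl(1-\frac\eps2\Bigr)\ge0 .
\]
Put $\zeta=(1+t/t_1)h(\xi)$. Since $1-\theta\ge\frac\eps4\min\{1,\xi\}$, we have $\zeta/(1-\theta)\le8A/\eps=(2t_1)^{-\beta}$. Hence
\[
 (\partial_t-\Delta)\zeta\ge\frac\zeta{2t_1}\ge(1-\theta)\Bigl(\frac\zeta{1-\theta}\Bigr)^p .
\]
The function $\bar u:=\theta u^*+\zeta$ is a convex combination of $u^*$ and $\zeta/(1-\theta)$. By convexity, $\bar u_t-\Delta\bar u\ge\bar u^p$ in $\Sigma$.

\medskip
\textbf{Step 2: comparison.}
On $\{\xi=0\}$ we have $u=\bar u$. Let $|x|=1$. If $\xi\ge1$, then $u\le K\le\zeta$. If $\xi\le1$, then $|x-x^*|=2\xi\sqrt t\le1/2$, and
\[
 u-\theta u^*\le|u-u^*|+(1-\theta)u\le3K\xi\le\zeta .
\]
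So $g=(u-\bar u)_+$ vanishes on the lateral boundary of $\Sigma$. Since $x_1>\lambda_0$ in $\Sigma$, both $u$ and $g$ are bounded there. Also $g\le|u-u_0|+(K-h(\xi))_+$, so $\int g^2dx\to0$ as $t\downarrow0$. Gronwall's inequality for $\int g^2dx$ gives $g=0$.

Thus $u(t_1,x)\le u(t_1,x^*)+2A$ for the reflection in any plane at distance greater than $\eps\sqrt{t_1}$ from the origin, with $x$ on the far side. The plane bisecting $x$ and $x'$ has distance at least $(|x|-|x'|)/2$ from the origin. The lemma follows with $K_1=2^{5+\beta}A$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:remove}}

Now $\sigma>0$. We use the local setting of Section~\ref{sec:setting} and consider only small $t$.

\medskip
\textbf{Step 1: the outer region.}
Let $r(t)=4K_1t^{1/2+\beta}$. For $r(t)/2\le|x|\le1$, Lemma~\ref{lem:reflect} and \eqref{eq:kaplan} give
\[
 u(t,x)\le\inf_{B_{|x|/2}}u(t)+K_1\le C|x|^{-2\beta}.
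\]
Interior estimates in $(t-|x|^2/4,t]\times B_{|x|/2}(x)$ then give
\begin{equation}\label{eq:outer}
 u+|x||\nabla u|+|x|^2|u_t|\le C|x|^{-2\beta}\qquad\bigl(r(t)\le|x|\le\sqrt t\bigr).
\end{equation}
If $u$ is radially nonincreasing, \eqref{eq:outer} holds for all $0<|x|\le\sqrt t$, directly by \eqref{eq:kaplan}. In either case Lemma~\ref{lem:gauss} gives
\begin{equation}\label{eq:outergauss}
 u\le K+C|x|^{-2\beta}e^{-|x|^2/(6t)}\qquad\bigl(r(t)\le|x|\le1\bigr).
\end{equation}
Since $r(t)=o(\sqrt t)$, every subsequential limit of $u_\lambda$ as $\lambda\downarrow0$ satisfies the hypotheses of Proposition~\ref{prop:liouville}. Therefore
\begin{equation}\label{eq:vanish}
 u_\lambda,\ \nabla u_\lambda,\ \partial_tu_\lambda\to0\quad\text{locally uniformly in }(0,\infty)\times(\R^N\setminus\{0\}).
\end{equation}

\medskip
\textbf{Step 2: an inequality for the core.}
Fix $c$ with $N/(p+1)<c<(N-2)/2$. For a radius $R=R(t)$ with $|RR'|\le1$, put
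\[
 J_R=\int_{B_R}j_c,\qquad D_R=\int_{B_R}\bigl(|\nabla u|^2+u^{p+1}\bigr),\qquad
 \omega_R=\max_{|x|=R}R^{2\beta}\bigl(u+R|\nabla u|+R^2|u_t|\bigr),
\]
and $b_R=(\omega_R^2+\omega_R^{p+1})R^{2\sigma}$. The flux of $X_c$ and the term coming from the motion of $\partial B_R$ are both $O(b_R)$. So \eqref{eq:identity} gives, with $\delta=\delta(N,p)>0$,
\begin{equation}\label{eq:JD}
 J_R'\le-\delta D_R+Cb_R .
\end{equation}
The Poincar\'e inequality $\int_{B_R}u^2\le CR^2\int_{B_R}|\nabla u|^2+CR\int_{\partial B_R}u^2$ gives $|J_R|\le CR^2(D_R+b_R)$. Hence, with $c_0=c_0(N,p)>0$,
\begin{equation}\label{eq:JJ}
 J_R'\le-c_0R^{-2}|J_R|+Cb_R .
\end{equation}
Fix $\eps\in(0,1)$ such that $k:=c_0/\eps^2>\sigma+1$, and write $J=J_{\eps\sqrt t}$.

\medskip
\textbf{Step 3: $J$ is bounded above.}
Wherever \eqref{eq:outer} holds we have $|j_c|\le C|x|^{-4\beta}$, which is integrable. This settles the radially nonincreasing case. In the other case it remains to bound $J_{r(t)}$.

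By \eqref{eq:growth} there are $t_n\downarrow0$ such that $H_n=\max\{\|u(t_n)\|_\infty,t_n^{-\beta}\}$ satisfies $t_n^{2\beta}\log H_n\to0$. Comparison with the ordinary differential equation gives $u\le2H_n$ in $[t_n,s_n]\times B_1$, where $s_n=t_n+c'H_n^{1-p}\le2t_n$ and $c'=c'(p)>0$. The interior gradient estimate gives $J_r(s_n)\le CH_n^{p+1}$.

By \eqref{eq:outer}, $b_r$ is bounded. Define $c_1>0$ by $c_0r(t)^{-2}=2\beta c_1t^{-1-2\beta}$. Then \eqref{eq:JJ} gives
\[
 \bigl(e^{-c_1t^{-2\beta}}J_r\bigr)'\le Ce^{-c_1t^{-2\beta}} .
\]
Integrate from $s_n$ to $t$. Since $e^{-c_1s_n^{-2\beta}}H_n^{p+1}\to0$, we obtain $J_r(t)\le Ct$. Thus $J\le C$.

\medskip
\textbf{Step 4: the scaled energy tends to zero.}
By \eqref{eq:vanish}, $b_{\eps\sqrt t}=o(t^\sigma)$. So \eqref{eq:JJ} gives both
\[
 (t^kJ)'\le o(t^{\sigma+k})\qquad\text{and}\qquad(t^{-k}J)'\le o(t^{\sigma-k}).
\]
Integrating the first from $0$, with Step~3, gives $J\le o(t^{\sigma+1})$. Integrating the second from $t$ to a fixed time, with $k>\sigma+1$, gives $-J\le o(t^{\sigma+1})$. Now \eqref{eq:JD} gives $\int_{t/4}^tD_{\eps\sqrt s}\,ds=o(t^{\sigma+1})$. After rescaling and using \eqref{eq:vanish} outside the core, this becomes
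\[
 \int_{1/4}^1\!\int_{B_2}\bigl(|\nabla u_\lambda|^2+u_\lambda^{p+1}\bigr)\,dx\,dt\to0\qquad(\lambda\downarrow0).
\]

\medskip
\textbf{Step 5: conclusion.}
Let $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$ and $\psi=1$ on $B_1$. By \eqref{eq:vanish}, $z=\psi u_\lambda$ solves $z_t-\Delta z=z^p+h$ for $1/4\le t\le1$, with $\|h\|_\infty\to0$. By Step~4, its $H^1$ norm tends to zero at suitable times in $[1/4,1/2]$. Lemma~\ref{lem:epsreg} gives $\sup_{B_1}u_\lambda(1)\to0$. Together with \eqref{eq:outergauss} and \eqref{eq:vanish}, this means that $t^\beta\|w(t)\|_\infty\to0$. By Lemma~\ref{lem:small}, $w\equiv0$. \qed

\subsection{Proof of Proposition~\ref{prop:critical}}

Fix $T$ below the existence time of $V$, and $b>0$ such that $V\ge b$ on $[0,T]\times\overline{B_{1/2}}$. Let $\phi\in C_c^\infty(B_1)$ be radial and nonincreasing, with $\phi=1$ on $B_{1/2}$. For small $\delta>0$, call $A\ge0$ \emph{admissible} if the solution $u$ with datum $u_0+A\delta^{-1/2}\phi(\cdot/\delta)$ exists beyond $T$. These solutions are radially nonincreasing and lie above $V$. By \eqref{eq:kaplan}, $A\le C$, so their data are bounded in $H_0^1$.

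Fix a small $\eta>0$. Constants below may depend on $\eta$, but not on $\delta$ or the admissible $A$. By \eqref{eq:kaplan},
\begin{equation}\label{eq:half}
 u\le C|x|^{-1/2}\qquad(t\le T-\eta).
\end{equation}

\textbf{Step 1: a good time.}
The energy $E=\int e\,dx$ is nonincreasing, and $\frac d{dt}\|u\|_2^2\ge-4E$. With \eqref{eq:half} this gives $E(\eta)\ge-C$, and so $\int_0^\eta\|u_t\|_2^2\le C$. Choose $t_1\in(0,\eta)$ such that $g=u_t(t_1)$ has $\|g\|_2\le C$.

\medskip
\textbf{Step 2: $u(t_1,0)\le C$.}
Let $\psi(r)=ru(t_1,r)$. Then $\psi''+r^{-4}\psi^5=rg$ and $\int_0^rs|g|\,ds\le C\sqrt r$. For $r<r_2\le1/2$ it follows that
\[
 br_2\le\psi(r_2)\le C\sqrt r+(r_2-r)\bigl(\psi'(r)+C\sqrt{r_2}\bigr).
\]
Choosing first $r_2$ and then $r_3$ small, we obtain $\psi'\ge b/2$ on $(0,r_3]$. Monotonicity of $u$ gives $r\psi'\le\psi$. The Pohozaev function
\[
 \Pi=\tfrac12(r\psi'-\psi)\psi'+\tfrac16r^{-3}\psi^6\quad\text{satisfies}\quad\Pi'=rg\,(r\psi'-\tfrac12\psi),\quad\Pi(0)=0 .
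\]
So $|\Pi|\le C\psi\sqrt r\le\frac18\psi\psi'$ on $(0,r_3]$, after decreasing $r_3$. With $\nu=r^{-1/2}\psi$, we conclude that on this interval
\begin{equation}\label{eq:neck}
 r\psi'/\psi\le\tfrac12\quad\Longrightarrow\quad r\psi'/\psi\le\tfrac43\nu^4\ \text{ and }\ \nu'\le0 .
\end{equation}

Suppose that $h=u(t_1,0)\to\infty$ along a sequence of admissible solutions. The functions $h^{-1}u(t_1,h^{-2}\cdot)$ are radial and bounded by $1$, and they solve $\Delta W+W^5=0$ up to an error $O(h^{-2})$ in $L^2$. They therefore converge to $W=(1+r^2/3)^{-1/2}$, locally in $C^1$ for $r>0$. For a large fixed $R$, both $r\psi'/\psi$ and $\frac43\nu^4$ are then below $1/4$ at $r_1=Rh^{-2}$. By \eqref{eq:neck}, $r\psi'/\psi\le1/4$ on $[r_1,r_3]$. Thus
\[
 br_3\le\psi(r_1)(r_3/r_1)^{1/4}\le Cr_1^{1/4}\to0,
\]
a contradiction.

\medskip
\textbf{Step 3: the bound persists.}
We use an intersection argument of the kind introduced in \cite{GV}. By local theory, $\|u(t_2)\|_{C^1(B_{1/2})}\le C_1$ at some $t_2\le2\eta$. Let $W_h=hW(h^2\cdot)$, so that $W_h'=-\frac13h^2rW_h^3$. For large $h$ we have $W_h(0)>C_1$, $W_h(1/2)\le b/2$, and $W_h'<-C_1$ wherever $b\le W_h\le C_1$. Hence $d=u-W_h$ has exactly one zero in $0\le r\le1/2$ at time $t_2$. At $r=1/2$ we have $d\ge b/2$ up to time $T$.

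The number of zeros of such a radial solution of a linear equation is nonincreasing, and it drops when $d$ vanishes at $r=0$ \cite{CP}. Suppose that $u(t_3,0)=h$ for some $t_3\in(t_2,T-3\eta]$. Then $d>0$ in $B_{1/2}$ for $t>t_3$, and so $d_t-\Delta d\ge5W_h^4d\ge0$ there. The boundary values give $d(T-2\eta)\ge c>0$ in $B_{1/2}$.

Since $\int(5W^6-|\nabla W|^2)>0$, the operator $\Delta+5W^4$ has a positive principal Dirichlet eigenvalue $\mu_0$ on a large ball. Comparison with the rescaled eigenfunction gives $d(T-\eta)\ge c\,e^{\mu_0h^4\eta}$ at $r=h^{-2}$. For a large fixed $h$ this contradicts \eqref{eq:half}. Hence $u\le C$ on $[2\eta,T-3\eta]\times B_1$.

\medskip
\textbf{Step 4: the limit.}
Let $u^\delta$ correspond to the supremum of the admissible $A$. By Step~3 and continuous dependence, it exists on $[0,T)$ and obeys the same bounds. It does not exist beyond $T$, because admissibility is an open condition. Along a sequence $\delta\downarrow0$, $u^\delta$ converges locally uniformly in $(0,T)\times\overline{B_1}$ to a radially nonincreasing solution $u$. By \eqref{eq:half} and Lemma~\ref{lem:gauss}, $u\in\PP^+_{T/2}(B_1,u_0)$.

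If $u$ were bounded, then $u^\delta(T/2)\to V(T/2)$ uniformly. For small $\delta$ the solution $u^\delta$ would then exist beyond $T$, a contradiction. \qed

\section{Further remarks and comparison with earlier work}\label{sec:remarks}

\subsection{What was known}

Table~\ref{tab} compares our results with earlier ones.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}l>{\raggedright\arraybackslash}p{6.2cm}>{\raggedright\arraybackslash}p{6.2cm}@{}}
\toprule
Range & Earlier work & This paper\\
\midrule
$p=p_F$ & Existence, and rigidity in a Gaussian class \cite{Torebek} & All nonnegative singularities, and all signed ones with strong $L^1$ trace\\
$p_F<p<p_S$ & Existence and uniqueness of the radial profile \cite{HW,Yanagida,DH}; the bound $Ct^{-\beta}$ \cite{PQS,Quittner} & Every nonremovable nonnegative singularity has this profile; three solutions up to scaling\\
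$p\ge p_S$ & No radial self-similar solution with zero datum \cite{HW} & No nonnegative solution issues from a point; local removability for $p>p_S$ under \eqref{eq:growth}\\
\bottomrule
\end{tabular}
\caption{Isolated initial singularities of \eqref{eq:main}.}\label{tab}
\end{table}

The range $p<p_F$ is essentially contained in the theory of measure data \cite{AD}, and we included it to complete the list. Radial symmetry of rapidly decaying profiles is due to Naito and Suzuki \cite{NS}. The energy in Lemma~\ref{lem:conv} was used by Kavian \cite{Kavian} for the limit $t\to\infty$. Singular solutions on bounded domains were constructed by Baras \cite{Baras}, by Cazenave, Dickstein, Naumkin and Weissler \cite{CDNW} for data that are exactly homogeneous or zero near the point, and by Torebek \cite{Torebek} at $p=p_F$. Theorem~\ref{thm:line} allows any bounded nonnegative datum and shows that its list of solutions is complete.

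The three regimes of Theorem~\ref{thm:local} parallel the elliptic results of \cite{Lions,Aviles,GS}, with $p_F$ in the role of $N/(N-2)$. The parallel ends above $p_S$, where the elliptic equation still has the singular solution $C|x|^{-2\beta}$. Solutions that stay singular for $t>0$, such as the self-similar ones of Naito \cite{Naito}, are not punctured solutions and lie outside our setting.

\subsection{Scope of the results}

The singularity must be isolated for removability to hold. If $p\ge p_S$, let $d<N$ be the largest dimension in which $p$ is Sobolev subcritical. Then $p>1+2/d$, and the Haraux--Weissler solution in $d$ variables has zero initial value and is singular along $\R^{N-d}$.

Three local questions are not settled here. We do not know whether \eqref{eq:growth} can be dropped for nonradial solutions. We have no local classification at $p=p_S$ over nonzero data. Finally, we classify solutions of changing sign only at $p=p_F$. For $p_F<p<p_S$ their list is infinite, since there are rapidly decaying profiles with arbitrarily many zeros \cite{Weissler}.

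\appendix
\section{Auxiliary estimates}

\subsection{A continuity argument}

\begin{lemma}\label{lem:boot}
Let $m\ge0$ be continuous on $[t_0,t_1]$, let $A,\eps>0$, and suppose that
\[
 m(t)\le\eps(t-s)^{-\beta}\exp\Bigl(A\int_s^tm^{p-1}\Bigr)\qquad(t_0\le s<t\le t_1).
\]
If $2^{\beta+A}\eps<1$, then $m(t)\le2^{\beta+A}\eps(t-t_0)^{-\beta}$.
\end{lemma}

\begin{proof}
Let $\Phi(t)=\max_{t_0\le s\le t}(s-t_0)^\beta m(s)$. Taking $s=(t+t_0)/2$ in the hypothesis gives $\Phi\le2^{\beta+A\Phi^{p-1}}\eps$. The function $\Phi$ is continuous, starts at $0$, and cannot take the value $1$. So $\Phi<1$, and the claim follows.
\end{proof}

\subsection{Small energy implies a small supremum}

The following regularity statement is standard. Its proof uses the energy of Giga and Kohn \cite{GK}, in the manner of Souplet \cite{Souplet}.

\begin{lemma}\label{lem:epsreg}
Let $z_n\ge0$ be classical solutions of $\partial_tz_n-\Delta z_n=z_n^p+h_n$ in $[t_n,1]\times\R^N$, supported in a fixed ball, with $t_n\in[1/4,1/2]$. If $\|h_n\|_\infty+\|z_n(t_n)\|_{H^1}\to0$, then $\|z_n(1)\|_\infty\to0$.
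\end{lemma}

\begin{proof}
For $x_0\in\R^N$ and $t_0\in[3/4,1]$ let
\[
 Z(s,y)=(t_0-t)^\beta z_n\bigl(t,x_0+\sqrt{t_0-t}\,y\bigr),\qquad s=-\log(t_0-t).
\]
Then $Z_s=\Delta Z-\frac12y\cdot\nabla Z-\beta Z+Z^p+\tilde h$, where $|\tilde h|\le e^{-(\beta+1)s}\|h_n\|_\infty$. Below, $o(1)$ refers to $n\to\infty$ and is uniform in $x_0$, $t_0$ and $s$. The energy
\[
 \mathcal E=\int\Bigl(\frac{|\nabla Z|^2}2+\frac\beta2Z^2-\frac{Z^{p+1}}{p+1}\Bigr)\rho\,dy
\]
is at most $o(1)$ at $t=t_n$ and satisfies $\mathcal E'\le\frac14\int\tilde h^2\rho$. So $\mathcal E\le o(1)$ for all later $s$. By Jensen's inequality, $Y=\int Z^2\rho$ satisfies
\[
 \tfrac12Y'=-2\mathcal E+\frac{p-1}{p+1}\int Z^{p+1}\rho+\int\tilde hZ\rho
 \ge\frac{p-1}{p+1}Y^{(p+1)/2}-o(1)\bigl(1+\sqrt Y\bigr).
\]
Since $Y$ stays finite for all $s$, we must have $Y\le o(1)$. Now $\int Z\rho=(t_0-t)^\beta\bigl(e^{(t_0-t)\Delta}z_n(t)\bigr)(x_0)$, and this is at most $\sqrt Y$. By comparison, $m(t)=\|z_n(t)\|_\infty$ satisfies
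\[
 m(t_0)\le\bigl(o(1)(t_0-t)^{-\beta}+\|h_n\|_\infty\bigr)\exp\Bigl(\int_t^{t_0}m^{p-1}\Bigr)\qquad(3/4\le t<t_0\le1).
\]
Lemma~\ref{lem:boot} gives $m(1)\to0$.
\end{proof}

\end{document}
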